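# Mean curvature flow through singularities in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mean convex neighbourhood theorem for all cylindrical singularities in every codimension. We use it to show that every closed immersed $n$-manifold with $|A|^2<\frac4{3n}|H|^2$ has a unique mean curvature flow through singularities, bubble-sheets included. Consequently, for $n\ge4k$, a closed $n$-manifold admits an immersion with $|A|^2<\frac1{n-k}|H|^2$ if and only if it bounds a handlebody with handles of index at most $k-1$.

## 1. Introduction

### Previous results

Andrews and Baker [AB] proved that $|A|^2<c|H|^2$ is preserved when $c\le\frac4{3n}$. This includes *quadratic $k$-convexity*, $|A|^2<\frac1{n-k}|H|^2$, for $n\ge4k$. They settled $k=1$. Lynch and Nguyen [LN] constructed a flow with surgery for $k=2$, classified the manifolds, and posed the problem for general $k$.

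For $k\ge3$, the results I know, such as Naff's planarity estimate and the Lynch–Nguyen convexity estimate, stop at the first singular time. On the topological side there are homology vanishing theorems of Lawson–Simons type. The obstacle is the singularity $S^j\times\mathbb R^{n-j}$ with $n-j\ge2$.

For hypersurfaces, Ilmanen's mean convex neighbourhood conjecture was proved for necks by Choi–Haslhofer–Hershkovits and Choi–Haslhofer–Hershkovits–White. Bamler–Lai (preprints, 2025) proved it for all cylinders. These proofs classify ancient flows.

### New results

Let $N>n\ge2$. We use the following terms.

- A *flow* is an $n$-dimensional integral Brakke flow that is unit-regular and cyclic mod 2.
- $\mathcal C_j$ is the cylinder $S^j(\sqrt{-2jt})\times\mathbb R^{n-j}$, $1\le j\le n$, in any linear $(n+1)$-plane.
- A point is *cylindrical of type $j$* if some tangent flow there is $\mathcal C_j$ with multiplicity one.
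- A *limit flow* at $X$ is a limit of blow-ups about points of the flow tending to $X$.
- A *model* is a static multiplicity-one plane, or an ancient convex noncollapsed flow of hypersurfaces in an affine $(n+1)$-plane, smooth until it becomes extinct.

**Theorem A.** *Let $X_0$ be a cylindrical point of type $j$ of a flow in an open subset of $\mathbb R^N\times\mathbb R$. In a spacetime neighbourhood of $X_0$:*

1. *every limit flow is a model with $|A|^2\le|H|^2/j$;*
2. *every singular point is cylindrical of type at least $j$;*
3. *$H\ne0$ at regular points, and distinct time slices are disjoint.*

In higher codimension, sheets must be allowed to pass through each other.

**Definition.** A *singular flow* on $[0,T)$ from a closed immersion $F_0:M^n\to\mathbb R^N$ is a metrizable space $\mathcal M$ with a continuous map $\Phi=(F,t):\mathcal M\to\mathbb R^N\times[0,T)$ such that:

- $t$ is proper, and for small times $\mathcal M$ is the classical flow from $F_0$;
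- each point with $t>0$ has an open neighbourhood that $\Phi$ maps homeomorphically onto the support of a flow in an open subset of spacetime, all of whose singular points are cylindrical.

Fix $\frac1n<c_0\le\frac4{3n}$, and let $m$ be the least integer greater than $1/c_0$. Call an immersion *pinched* if $|A|^2<c_0|H|^2$. For quadratic $k$-convexity, $n-m=k-1$.

**Theorem B.** *Every closed pinched immersion has a singular flow on $[0,\infty)$, unique up to a homeomorphism that fixes $M$ and commutes with $\Phi$. It becomes extinct in finite time, and its regular part is pinched. Its singular points have type at least $m$ and form a set of parabolic Hausdorff dimension at most $n-m$.*

**Theorem C.** *A closed $n$-manifold $M$ has a pinched immersion into some Euclidean space if and only if $M=\partial W$, where $W$ is compact and built from handles of index at most $n-m$. Every pinched immersion extends to an immersion of such a $W$.*

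**Corollary D.**

1. *No exotic sphere has an immersion with $|A|^2<\frac4{3n}|H|^2$.*
2. *For $n\ge12$, every finitely presented group is the fundamental group of a closed quadratically $3$-convex $n$-manifold. The simply connected ones are exactly $S^n$ and the connected sums of linear $S^{n-2}$-bundles over $S^2$.*

The case $k=2$ of Theorem C recovers the classification in [LN]. The bound $c_0\le\frac4{3n}$ is not improved here.

In codimension one, Theorem A is due to Bamler–Lai. Our proof does not use their work and needs no classification of ancient flows. Point-picking produces a flow that is nearly a model *at every point*, at all scales above one. Such flows form a compact class, in which a sliding argument applies.

I borrow point-picking from Perelman, sliding from Berestycki–Nirenberg, and codimension reduction by caloric functions from Colding–Minicozzi. The use of elliptic regularization to obtain estimates follows White and Haslhofer–Kleiner. Singular spacetimes and the weighted uniqueness argument are modelled on Kleiner–Lott and Bamler–Kleiner. The literature is cited from memory.

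## 2. Conventions and quoted results

We identify a flow $\mathcal M$ with its closed spacetime support, with slices $M_t$. Write $\Box=\partial_t-\Delta$ and $P(X,r)=B(x,r)\times(t-r^2,t+r^2)$. The flow $\mathcal M_{X,r}$ is obtained by moving $X$ to the origin and dilating parabolically by $1/r$.

The *regularity scale* $\rho(X)$ is the supremum of those $r$ for which the flow is smooth in $P(X,r)$ with $|A|\le1/r$. The entropies of the $\mathcal C_j$ satisfy $\frac74>\lambda_1>\dots>\lambda_n>1$.

**(B1) Compactness** [Il, W4, SW]. Flows with locally bounded mass subconverge to a flow, and the supports converge. Huisken's monotonicity formula and its local form hold. Gaussian density is upper semicontinuous and at least $1$ on the support. Limit flows at $X$ have entropy at most the density at $X$.

**(B2) Regularity** (Brakke; [W3, ST]). Suppose $(x,t)$ is in the support of an integral Brakke flow with bounded area ratios, and its Gaussian ratio at scale $r$ is below $1+\varepsilon$, with $\varepsilon$ small. Then the flow is a smooth graph in $B(x,\varepsilon r)\times(t-\varepsilon^2r^2,t)$, with uniform estimates.

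Hence convergence is smooth near regular points of a limit. Among flows with densities below $2$, the function $\rho$ is continuous under convergence and regular points are dense.

**(B3) Stratification** [W1, W4]. For a flow of hypersurfaces with densities below $2$, the singular set has parabolic dimension at most $n-1$. In any codimension, the points all of whose tangent flows are $\mathcal C_j$ with $j\ge m$ have parabolic dimension at most $n-m$.

**(B4) Maximum principle** [Il, AS]. If a smooth ambient function $\varphi$ has a backward-in-time local maximum on a flow, then $\partial_t\varphi\ge\operatorname{tr}_SD^2\varphi$ there for some $n$-plane $S\perp D\varphi$. In particular, if $(x,t)\in\mathcal M$, then $\operatorname{dist}(x,M_{t-s})\le\sqrt{2ns}$.

**(B5) Ilmanen's localized avoidance** [CCMS, Appendix C]. Suppose two flows in $\mathbb R^{n+1}$ are disjoint for $a\le t\le b$, and $\phi=R^2-|x|^2-2n(t-a)$ is positive at $(0,b)$. Then their distance in $\{\phi>0\}$, measured in the metric $\phi^{-2}g_{\rm Euc}$, is nondecreasing on $[a,b]$.

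**(B6) Existence** [Il, W4, SW]. Let $E$ be an $n$-rectifiable mod 2 cycle of finite area in a closed Riemannian manifold. There is an integral Brakke flow with $\mu_t\to\mu_0=\mathcal H^n\llcorner E$ as $t\downarrow0$, which is unit-regular and cyclic for $t>0$.

A mean convex flow is *$\alpha$-noncollapsed* if each point is touched by interior and exterior balls of radius $\alpha/H$.

**(M1)** [HK1, Theorem 1.12]. Consider smooth $\alpha$-noncollapsed flows through $(0,0)$, with $H(0,0)$ bounded, on domains exhausting $\mathbb R^{d+1}\times(-\infty,0]$. A subsequence converges smoothly there to a convex noncollapsed flow.

**(M2)** [HK1, HK2; Wa, §4]. A nonflat model has $H>0$ and is $1$-noncollapsed. Its blow-downs are cylinders. Its support is the graph $\{t=U(x)\}$ of a concave function on the whole $(n+1)$-plane.

Applying (M1) at regular points of a limit shows that the set $\mathcal K$ of models through the origin is compact. Also, $|\nabla A|\le C(n)|H|^2$ on models.

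**Lemma 1.** *A model with entropy at most $\lambda_j$ satisfies $|A|^2\le|H|^2/j$.*

*Proof.* By (M1), the supremum of $|A|^2/|H|^2$ over all such nonflat models is attained. By the strong maximum principle, the ratio is constant on the maximizing model at all earlier times. It therefore equals $1/i$, where $\mathcal C_i$ is a blow-down. Since $\lambda_i\le\lambda_j$, we have $i\ge j$. ∎

We fix a metric inducing weak convergence of the measures $\mu_t\,dt$.

## 3. Proof of Theorem A

### 3.1 Four lemmas

**Lemma 2 (no return).** *Suppose $\mathcal M_i$ converges to a model and contains $(0,0)$ and $(x_i,s_i)$, where $x_i\to0$ and $\max\{|s_i|^{1/2},\rho_{\mathcal M_i}(0,0)\}=1$. Then $|s_i|\le C|x_i|$ for large $i$.*

*Proof.* The limit has $\rho(0,0)\le1$, so it is nonflat. It is therefore a graph $t=U(x)$, which forces $s_i\to0$. Thus $\rho(0,0)=1$, and the limit is regular at the origin with $H\ne0$. By smooth convergence, $(x,t)\mapsto x$ is uniformly bi-Lipschitz on $\mathcal M_i$ near the origin. ∎

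**Lemma 3 (contact propagates backwards).** *Let $\mathcal N,\mathcal N'$ be ancient flows in $\mathbb R^{n+1}$ through $(0,0)$, with $N_t\cap N'_{t'}=\emptyset$ whenever $t<t'\le0$. For every $T>0$, the set $N_{-T}\cap N'_{-T}$ contains a point with $|x|^2\le(2n+1)T$.*

*Proof.* Suppose not, and put $\phi=T-|x|^2-2nt$. The supports are closed, so the conformal distance between $N_{-T}$ and $N'_{-T+s}$ has a positive lower bound for all small $s>0$. By (B5), so does the conformal distance between $N_{-s}$ and $N'_0$. But $0\in N'_0$ and $\operatorname{dist}(0,N_{-s})\le\sqrt{2ns}$. ∎

For a flow through the origin, define
$$e(r)=r^{-1}\min_P\ \sup\{\operatorname{dist}(x,P):(x,t)\in\mathcal M,\ |x|\le r,\ -r^2\le t\le0\},$$
where $P$ ranges over linear $(n+1)$-planes. Note that $e\le1$.

**Lemma 4 (flattening).** *There is $\theta\in(0,1)$ such that $e(\theta)\le\frac12e(1)$ for every flow through the origin that is sufficiently close to some $\mathcal C_j$.*

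*Proof.* First let $w$ be caloric on $\mathcal C_j\cap P(0,1)$ for $t<0$, with $|w|\le1$. We claim that
$$|w-a-Bx|\le C(|x|^2+|t|)\quad\text{for some }|a|,|B|\le C.\tag{1}$$
In the coordinates $x=(\sqrt{2j|t|}\,\omega,y)$, the propagator from time $s$ to time $t$ is
$$e^{(t-s)\Delta_y}\,(t/s)^{-\Delta_\omega/2j}.$$
The first eigenvalues of $-\Delta_\omega/2j$ are $0,\frac12,1+\frac1j$. So the second factor equals $\Pi_0+(t/s)^{1/2}\Pi_1+O(t/s)$ on $L^\infty(S^j)$, where $\Pi_0,\Pi_1$ are the first two eigenprojections.

Apply Duhamel's formula to $\chi w$, where the cutoff $\chi(y,t)$ equals $1$ near the origin. Between the support of the derivatives of $\chi$ and points near the origin, the Euclidean kernel and its derivatives are $O(t-s)=O(|s|)$. Hence
$$w=w_0(y,t)+|t|^{1/2}w_1(y,t)\cdot\omega+O(|t|),$$
where $w_0,w_1$ have bounded derivatives. Taylor expansion gives (1).

Now suppose the lemma fails for a sequence $\mathcal M_i\to\mathcal C_j$. Their values $e_i=e(1)$ are positive and tend to zero. Rotate so that the optimal plane is $\{x''=0\}$, where $x=(x',x'')$. The caloric functions $x''/e_i$ are bounded by $1$ and subconverge to some $w$ satisfying (1).

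For large $i$, each component $\ell$ of the affine function $x''/e_i-a-Bx'$ therefore satisfies
$$|\ell|\le C\big(|x|^2+2n(t+\theta^2)+\theta^2\big)$$
on the parabolic boundary of $\mathcal M_i\cap(\bar B_1\times[-\theta^2,0])$. By (B4) this holds inside too. At the origin it gives $|a|\le C\theta^2$. The plane $x''=e_iBx'$ then shows that $e(\theta)\le C\theta e_i$. Since $C$ is independent of $\theta$, this is a contradiction for small $\theta$. ∎

**Lemma 5 (local noncollapsing).** *There is $R=R(d)$ with the following property. Let $\partial K_t$, $|t|\le1$, be a smooth, properly embedded, mean convex flow in $B_R\subset\mathbb R^{d+1}$. Suppose that at $t=-1$ it has $H\ge a>0$, and interior and exterior touching balls of radius $a$. Then it is $\alpha(d,a)$-noncollapsed in $B_1\times[-1,1]$.*

*Proof.* Put $\phi_l=l^2(4d+2)-|x|^2-2d(t+1)$ and $R=4\sqrt{4d+2}$. Since $\Box\phi_l=0$ and $\Box H\ge0$, we have $H\ge c\phi_3$. Thus $H\ge c$ on $\{\phi_2>0\}$.

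Next, $f=|A|^2/H^2$ satisfies
$$\Box f=2\langle\nabla\log H,\nabla f\rangle-2|\nabla(A/H)|^2.$$
Antisymmetrizing and using Codazzi's equation gives
$$2|\nabla(A/H)|^2\ge H^{-2}\big(|A|^2-\max_i\kappa_i^2\big)|\nabla\log H|^2.$$
If $f\ge4d$, the principal curvature $\kappa$ of largest modulus has $|\kappa|\ge2H$. The others then sum to at least $|\kappa|/2$ in modulus, so $|A|^2-\kappa^2\ge|A|^2/4d^2$. At such points,
$$\Box\log f\le C|\nabla\log f|^2-c|\nabla\log H|^2.$$
Also $\Box H^{-2}\le-2f$. At a maximum of $\log f+\beta H^{-2}+2\log\phi_2$ with $t>-1$ and $f\ge4d$, we obtain
$$0\le(C\beta^2-c)|\nabla\log H|^2-2\beta f+C\phi_2^{-2}.$$
For small $\beta$ this bounds $f\phi_2^2$. Hence $|A|\le CH$ on $\{\phi_1>0\}$.

The last step follows Brendle–Naff. For either sign, put
$$\mu(x)=\sup_{y\in\partial K_t\setminus\{x\}}\frac{\pm2\langle x-y,\nu(x)\rangle}{|x-y|^2}.$$
Where $\phi_1>0$ and $\mu/H$ is large, we have $\mu\ge3|A|$, and the supremum is attained with $0<|x-y|\le1$. Brendle's two-point computation [Br], which is local at $(x,y)$, gives
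$$\Box\mu\le|A|^2\mu-\sum_i\frac{2(\nabla_i\mu)^2}{\mu\mp\kappa_i}\le|A|^2\mu-\frac32\frac{|\nabla\mu|^2}\mu$$
in the viscosity sense. Therefore
$$\Box\log\frac H\mu\ge|\nabla\log H|^2+\frac12|\nabla\log\mu|^2\ge\frac13\Big|\nabla\log\frac H\mu\Big|^2.$$
So $(H/\mu)^{1/3}$ is supercaloric wherever it is small. The maximum principle gives $\phi_1^3\mu\le CH$ on $\{\phi_1>0\}$. ∎

### 3.2 A Liouville theorem

Call a pair $(X,r)$ with $X\in\mathcal M$ *good* if $\operatorname{dist}(\mathcal M_{X,r},\mathcal K)\le\delta$, and *bad* otherwise. Let $\mathcal G_\delta$ be the set of flows in $\mathbb R^N\times\mathbb R$ through the origin, with entropy at most $7/4$, for which every pair with $r\ge1$ is good. This set is compact, and it is invariant under $\mathcal M\mapsto\mathcal M_{X,r}$ for $r\ge1$.

**Proposition 6.** *If $\delta$ is small, every member of $\mathcal G_\delta$ is a model.*

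*Proof.* Let $\mathcal M\in\mathcal G_\delta$ be nonflat.

**Step 1: codimension one.** Each blow-down of $\mathcal M$ is backward self-similar and within $\delta$ of $\mathcal K$. By (B2), its Gaussian area is at least $1+\varepsilon$. The only nonflat backward self-similar models are cylinders. By compactness,

$(*)$ *for all large $r$, $\mathcal M_{0,r}$ is within $\eta(\delta)$ of a cylinder, where $\eta(\delta)\to0$ as $\delta\to0$.*

Lemma 4 gives $e(r)\le2^{-l}e(\theta^{-l}r)\le2^{-l}$ for large $r$ and all $l$. So $\mathcal M$ lies in an $(n+1)$-plane for $t\le0$. By (B4) it does so for all time.

**Step 2: the time slices are disjoint.** Suppose a nonflat member of $\mathcal G_\delta$ contains $X=(x,t)$ and $(x,t+s)$, with $s>0$. For small $\delta$, Lemma 2 shows that $(X,\max\{\sqrt s,\rho(X)\})$ is bad. Hence
$$s<1\quad\text{and}\quad\rho(X)<1.\tag{2}$$

If such configurations exist, let $s_0$ be the supremum of $s$ over all of them, in all nonflat members of $\mathcal G_\delta$. By (2) and compactness, some nonflat $\mathcal N\in\mathcal G_\delta$ contains $(0,0)$ and $(0,s_0)$.

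By maximality of $s_0$, Lemma 3 applies to $\mathcal N$ and $\mathcal N-(0,s_0)$. For every $T$ it gives a point $y\in N_{-T}\cap N_{-T+s_0}$ with $|y|^2\le(2n+1)T$. Now (2) gives $\rho(y,-T)<1$, whereas $(*)$ gives $\rho(y,-T)\ge c\sqrt T$. This is a contradiction.

**Step 3: the arrival time.** Replace $\mathcal M$ by $\mathcal M_{0,r}$ with $r$ large. We claim that $\{x\}\times[-1,1]$ meets $\mathcal M$ whenever $|x|\le1$.

Suppose not, and complete this segment to a loop as follows. At time $1$, move to a point well outside the time $-1$ cylinder of $(*)$. Descend to time $-1$, and return radially to $x$. This loop meets $\mathcal M$ exactly once, transversally, at a regular point.

By (B3), the singular set is $\mathcal H^n$-null in $\mathbb R^{n+2}$, so a generic spanning disc misses it. The number of intersections must then be even, a contradiction.

Since $r$ is arbitrarily large, Step 2 shows that $\mathcal M$ is the graph of a locally bounded function $U:\mathbb R^{n+1}\to\mathbb R$. The graph is closed, so $U$ is continuous. By (B4), $U$ is a viscosity solution of the case $\epsilon=0$ of
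$$\Big(\delta_{ij}-\frac{u_iu_j}{\epsilon^2+|Du|^2}\Big)u_{ij}=-1.\tag{3}$$

**Step 4: smooth approximation.** Keep the scaling of Step 3, and take $R=R(n+1)$ from Lemma 5. For smooth $g$ and large $K$, the functions $g\pm K(4R^2-|x|^2)$ are barriers for (3) on $B_{2R}$, for every $\epsilon$. The gradient of a solution obeys the maximum principle. So, for $\epsilon>0$, the Dirichlet problem for (3) on $B_{2R}$ is smoothly solvable.

Take solutions $u_\epsilon$ whose boundary values converge uniformly to $U$. By the barriers, their upper and lower relaxed limits equal $U$ on the boundary. Comparison holds for $\epsilon=0$, because multiplying a subsolution by a constant slightly below $1$ makes it strict (cf. [ES, §7]). Thus $u_\epsilon\to U$ uniformly.

The graphs $z=(u_\epsilon(x)-t)/\epsilon$ are smooth mean convex flows in $B_{2R}\times\mathbb R$. The regions below them converge to $\{U\ge t\}\times\mathbb R$. Their slices foliate $B_{2R}\times\mathbb R$, so they minimize area among outward competitors [W2]. Near a regular point of $\mathcal M\times\mathbb R$, their area ratios at small scales are therefore close to $1$. By (B2), the convergence is smooth there.

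In particular, by $(*)$, these flows are $C^2$-close to a cylinder in $B_R$ at time $-1$. By Lemma 5 they are $\alpha(n)$-noncollapsed in $P(0,1)$.

**Step 5: conclusion.** Undo the scaling, and let $r\to\infty$ with $\epsilon$ sufficiently small. We obtain smooth $\alpha(n)$-noncollapsed flows on exhausting domains that converge to $\mathcal M\times\mathbb R$, smoothly near its regular points. By (M1), $\mathcal M$ is smooth, convex and noncollapsed up to the time of any regular point. Regular points are dense, so $\mathcal M$ is a model. ∎

### 3.3 Point-picking

Fix $\delta$ as in Proposition 6, and let $\mathcal M^i=\mathcal M_{X_0,r_i}\to\mathcal C_j$. We claim that, for large $i$, all pairs with $X\in\mathcal M^i\cap P(0,1)$ and $r\le1$ are good.

Suppose this fails along a subsequence. Let $\eta_i$ be the supremum of $r\le1$ over bad pairs with $X\in P(0,2)$. Since $\mathcal C_j$ is a model, $\eta_i\to0$.

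Start with a bad pair in $P(0,1)$. As long as possible, replace $(X,r)$ by a bad pair $(X',r')$ with
$$2r\le r'\le1,\qquad X'\in P(X,\eta_i^{-1/2}r).$$
The total parabolic displacement is at most $2\eta_i^{1/2}$. So the process stays in $P(0,2)$ and ends at a bad pair $(X_i,s_i)$.

Any limit of $\mathcal M^i_{X_i,2s_i}$ lies in $\mathcal G_\delta$, and is therefore a model. This contradicts the badness of $(X_i,s_i)$, and proves the claim.

Thus every limit flow at a point near $X_0$ lies in $\mathcal G_\delta$, and so is a model. Models have entropy in $\{1,\lambda_n,\dots,\lambda_1\}$, so upper semicontinuity bounds the entropy of these limit flows by $\lambda_j$. Lemma 1 gives assertion 1, and assertion 2 follows.

Blowing up at the scale $\rho$ shows that $|H|\ge c/\rho$ at regular points near $X_0$. Lemma 2 with $x_i=0$ gives disjointness of the time slices. ∎

## 4. Existence

Fix a pinched $F_0$. Choose $c\in(1/m,c_0)$ so that $Q=c|H|^2-|A|^2$ is positive initially.

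### 4.1 Estimates

Write $A=h\,H/|H|+A^-$. Andrews and Baker proved that
$$\Box Q\ge2\big(|\nabla A|^2-c|\nabla H|^2\big)+2\Big(c|h|^2|H|^2-|h|^4-4|\mathring h|^2|A^-|^2-\tfrac32|A^-|^4\Big)$$
and that $|\nabla H|^2\le\frac{n+2}3|\nabla A|^2$. Where $Q>0$, the last bracket exceeds $|A|^2Q$ by
$$|A^-|^2\Big(\big(\tfrac2n-c\big)|H|^2-2|\mathring h|^2-\tfrac12|A^-|^2\Big)\ge\big(\tfrac4n-3c\big)|A^-|^2|H|^2\ge0.$$
Hence
$$\Box Q\ge2|A|^2Q+\tfrac29|\nabla A|^2.\tag{4}$$

**Lemma 7.** *On a singular flow from $F_0$, all singular points have type at least $m$. Near each of them $Q\ge C^{-1}\rho^{-2}$, so $Q\to\infty$ there. On the regular set,*
$$|H|^2\le CQ,\qquad|\nabla A|\le C|H|^2,\qquad t\le C,$$
*where $C$ depends only on $F_0$ and $c$.*

*Proof.* The singular points of type less than $m$ form a closed set. Work before the earliest one, if any exists. Since $c>1/m$, Theorem A gives the lower bound for $Q$ near singular points.

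The minimum of $Q$ is therefore attained on the regular set, and (4) keeps it positive. Since $c<1/(m-1)$, this excludes an earliest singular point of type less than $m$.

The same argument with a slightly smaller $c$ gives $|H|^2\le CQ$. The inequality $\Box Q\ge\frac2{nc}Q^2$ bounds the lifetime.

By the computation in [LN, Theorem 4.1], $Z=|\nabla A|^2/Q^2$ satisfies
$$\Box Z\le QZ\big(C|A|^2/Q-\tfrac29Z\big)+2\langle\nabla\log Q,\nabla Z\rangle.$$
By Theorem A, $\limsup Z\le C(n,c)$ at the singular set. The maximum principle bounds $Z$. ∎

The function $Q$ also lets us ignore the singular set in other maximum principles.

**(MP)** *Suppose $\Box v\ge av$ on the regular set, where $0\le a\le|A|^2$, and $v\ge-C(1+Q)^{1/2}$ on compact time intervals. If $v\ge0$ at the initial time and on any lateral boundary, then $v\ge0$.*

Indeed, $v+\epsilon Q$ tends to $+\infty$ at the singular set and is a strict supersolution. So it has no first zero.

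### 4.2 Separating the sheets

Let $\mathcal M$ be a singular flow on $[0,T)$ with $T<\infty$. By a partition of unity, its image counted with multiplicity is a Brakke flow. The same holds over an open set $O$ for any open and closed subset of $\Phi^{-1}(O)$.

Fix $x_0$ and rescale about $(x_0,T)$ along any sequence $r_i\to0$. By monotonicity, after changing each $r_i$ by a factor in $[1,2]$,
$$\int_{t=-1}\big|H+\tfrac12x^\perp\big|^2e^{-|x|^2/4}\to0.\tag{5}$$

**Lemma 8.** *Fix a large $R$. For large $i$, the rescaled time $-1$ slice over $B_R$ is a disjoint union of open sets $S_0,S_1,\dots,S_l$, with $l$ bounded. The area of $S_0$ tends to zero. Each other $S_a$ is regular, and subconverges in $C^2$ with multiplicity one to the part in $B_R$ of a linear plane or of $S^j(\sqrt{2j})\times\mathbb R^{n-j}$, with $j\ge m$.*

*Proof.* For large $i$, no point over $B_R$ has $|H|=R$. Otherwise the gradient estimate would give a definite contribution to (5).

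Let $S_0=\{|H|>R\}$, including the singular points. Its area tends to zero by (5). Let the other $S_a$ be the components of $\{|H|<R\}$.

Applying the same observation with larger $R$ bounds the curvature at bounded intrinsic distance from $S_a$. So pointed limits based in $S_a$ are complete self-shrinkers $\Sigma$ with Euclidean area growth. They satisfy $|H|^2\le CQ$ and $|\nabla A|\le C|H|^2$. If $H$ vanishes somewhere, it vanishes everywhere, and $\Sigma$ is a plane.

Otherwise put $q=\sqrt Q$. Combining (4) with $\Box|H|\le|h|^2|H|$ gives
$$|H|\,\Box q-q\,\Box|H|\ge|A^-|^2q|H|+\frac{|H||\nabla A|^2}{9q}.$$
On a shrinker, $\Box$ acts on both $q$ and $|H|$ as $\frac12-\Delta+\frac x2\cdot\nabla$. This operator is symmetric for the Gaussian measure, so the left side integrates to zero. The bound $|H|\le|x|/2$ and the gradient estimate justify the integration.

Hence $A^-=0$ and $\nabla A=0$, so $\Sigma$ is a round cylinder. Pinching gives $j\ge m\ge2$, so the cylinder is simply connected and covered once. The area bound controls $l$. ∎

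A *sheet* over $O=B\times(T-\tau,T)$ is an open and closed subset of $\Phi^{-1}(O)$ whose image, counted with multiplicity, has Gaussian densities below $2$ on $B\times(T-\tau,T]$. Each preimage of a point contributes at least $1$ to the density, so $\Phi$ embeds every sheet.

**Lemma 9.** *For every $x_0$ there is such an $O$, with $x_0\in B$, over which $\mathcal M$ is a finite disjoint union of sheets.*

*Proof.* We must show that the pieces $S_a$ do not become connected later. Work in the rescaled flow, with $R$ large and then $i$ large. The constants below are independent of both.

For $a\ge1$, let $\psi=\psi_a\in[0,1]$ be a caloric function on the regular set for $t\ge-1$, with initial value $\chi(|x|/R)\mathbf 1_{S_a}$. Here $\chi=1$ on $[0,\frac12]$ and $\chi=0$ near $1$. Such functions are obtained from Dirichlet problems on an exhaustion, and they satisfy $\sum_a\psi_a\le1$.

Put $G=1+Q$. Local parabolic estimates and Lemma 7 give $|\nabla\psi|=O(G^{1/2})$ on compact time intervals.

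There is $\beta\in(0,1)$ with $|A(v,\cdot)|^2\le\beta|A|^2|v|^2$. This follows by compactness, because equality with $\beta=1$ would force $|A|=|H|$, contrary to pinching. The Bochner and Gauss equations give
$$\Box|\nabla\psi|^2=2|A(\nabla\psi,\cdot)|^2-2|\nabla^2\psi|^2,\qquad\text{so}\qquad\Box|\nabla\psi|\le\beta|A|^2|\nabla\psi|.$$
By (4), $\Box G^{\beta/2}\ge(\beta|A|^2-C)G^{\beta/2}$. Hence (MP) yields
$$|\nabla\psi|\le CR^{-1}G^{\beta/2}.$$

It follows that $\Box(\psi(1-\psi))=2|\nabla\psi|^2\le CR^{-2}G^\beta$. On the other hand, (4) shows that the *bounded* nonnegative function $v=C(t+1)+1-G^{\beta-1}$ satisfies $\Box v\ge C^{-1}G^\beta$. Another application of (MP) gives
$$\psi(1-\psi)\le CR^{-2}\big(v+|x|^2+2n(t+1)\big).$$
So over $B_{\sqrt R}\times[-1,0)$, the function $\psi$ takes no values in $[\frac1{10},\frac9{10}]$.

This dichotomy extends across a singular point $(x_1,t_1)$. In a chart, the slice at time $t_1-r^2$ in $B(x_1,10nr)$ is smooth and connected for small $r$. So either $\psi$ or $1-\psi$ is below $\frac1{10}$ on that slice. Comparison with
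$$\frac1{10}+\frac{|x-x_1|^2+2n(t-t_1+r^2)}{(10nr)^2}$$
keeps that function below $\frac12$ near $(x_1,t_1)$. If $t_1=-1$, start the comparison at time $-1$, where $\psi$ vanishes nearby.

Thus, over $B_{\sqrt R}\times[-1,0)$, the closures of the sets $\{\psi_a>\frac12\}$ are disjoint, open and closed. They start from the $S_a$, and their complement starts from $S_0$.

By local monotonicity, these sets have densities at most $(1+C/R)(\lambda_1+o(1))<2$ near $(0,0)$. The complement has densities $o(1)$ there, so it is empty there. ∎

By Lemma 8 and the density bound, at a point $(y,T)$ reached by a sheet, the backward tangent flows are either all multiplicity-one planes or all cylinders $\mathcal C_j$ with $j\ge m$.

Two sheets reaching $(y,T)$ either coincide or are disjoint over a small neighbourhood of that point. Otherwise one of them splits into two Brakke flows that both reach $(y,T)$, giving density at least $2$.

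We can therefore complete $\mathcal M$ by adding one point for each germ of a sheet reaching a point $(y,T)$. The closures of the embedded sheets serve as charts. By Lemma 9, the extended map $\Phi$ is, locally over its image, a finite disjoint union of closed embeddings. The image is bounded by (B4). So the completion $\overline{\mathcal M}$ is compact and metrizable.

### 4.3 Restarting the flow

**Lemma 10 (unfolding).** *A continuous, locally injective map $f$ from a compact metric space $K$ to $\mathbb R^N$ factors as an embedding $\iota:K\to Y$ into a flat $N$-manifold, followed by a local isometry $\pi:Y\to\mathbb R^N$.*

*Proof.* Choose $\sigma$ so that $f(p)\ne f(q)$ when $0<d(p,q)\le2\sigma$. Choose $r$ so that $|f(p)-f(q)|\ge2r$ when $\sigma\le d(p,q)\le2\sigma$.

Glue the balls $B(f(p),r)$ and $B(f(q),r)$ along their whole intersection whenever $d(p,q)<\sigma$. The choice of $r$ makes this identification transitive. Any two balls are glued along their whole intersection or not at all, so the quotient $Y$ is Hausdorff. Let $\iota(p)$ be the centre of the ball indexed by $p$. ∎

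Apply Lemma 10 to the time $T$ slice of $\overline{\mathcal M}$. Since $\pi$ is a local homeomorphism, the lift $\iota$ extends to a neighbourhood of that slice. For small $\tau$, the map $(\iota,t)$ embeds $\{t\ge T-\tau\}$ as a flow in $Y$. Regard a compact neighbourhood of its image as part of a closed Riemannian manifold.

By (B2) and (B3), the final slice has finite area and is smooth outside a closed set of dimension at most $n-2$. It is therefore a mod 2 cycle. Continue it by (B6).

The concatenated flow is unit-regular at time $T$. Indeed, a density-one point $X$ at that time is a limit of later points of the support, because $\mu_t\to\mu_T$. Applying (B2) at those points, with a fixed small scale, gives smoothness in a full neighbourhood of $X$.

All other points at time $T$ are cylindrical. By Theorem A and compactness, the new flow has only cylindrical singularities for a short time, during which it stays in the flat region. Composing with $\pi$ extends $\mathcal M$ beyond $T$.

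So a maximal singular flow, which exists by Zorn's lemma, is defined on $[0,\infty)$. Together with Lemma 7 and (B3), this proves Theorem B apart from uniqueness.

## 5. Uniqueness

**Lemma 11.** *Let $\mathcal N,\mathcal N'$ be models, with $\mathcal N$ nonflat. Suppose $\operatorname{dist}(x,N'_t)\le|H|^2$ at all regular points $(x,t)\in\mathcal N$ with $t\le0$ and $|H|<1$. Then $\mathcal N=\mathcal N'$ for $t\le0$.*

*Proof.* The cylindrical part of $N_{-T}$ lies within $C/T$ of $N'_{-T}$. So the two models have the same blow-downs and lie in the same $(n+1)$-plane.

Consider all pairs satisfying the hypothesis, and all points $(x,t)\in\mathcal N$ and $(x,t')\in\mathcal N'$ with $t,t'\le0$. Put $s=|t-t'|$ and $r=\max\{\sqrt s,\rho_{\mathcal N}(x,t)\}$. We claim that, along any sequence of such configurations,
$$r\to\infty\quad\Longrightarrow\quad s\to0.\tag{6}$$

After dilation by $1/r$, the hypothesis reads $\operatorname{dist}\le r^{-3}|H|^2$ where $|H|<r$. So the two limits coincide up to the later of the two times. They are nonflat and hence graphs, which forces $s/r^2\to0$. Both rescaled flows are then uniformly smooth near the base point, with speed bounded below. Thus $s/r^2\le Cr^{-3}$, which proves (6).

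By (6), $s_0=\sup s$ is finite. If $s_0>0$, then $r$ is bounded along a maximizing sequence, so $s_0$ is attained. Apply Lemma 3 to the two time translates that touch, in the appropriate order. It gives points of $N_{t-T}\cap N'_{t'-T}$ within $C\sqrt T$ of $x$. At these points $s=s_0$ and $\rho\to\infty$, contradicting (6).

So the two arrival times agree wherever both are nonpositive. Continuity and connectedness of the slices finish the proof. ∎

Suppose two singular flows from $F_0$ agree on $[0,T)$, where $T>0$. Their time $T$ slices are both given by the completion in §4.2. By Lemma 10, near time $T$ we may regard them as embedded flows $\mathcal M,\mathcal M'$ in one flat manifold, agreeing for $t\le T$.

On the regular set of $\mathcal M$, define
$$d=\min\{\operatorname{dist}(x,M'_t),\,Q^{-1/2}\},\qquad\eta(\tau)=\sup_{t\le T+\tau}d/Q.$$
We have $d/Q\le Q^{-3/2}$, and both flows are smooth near regular points at time $T$. Hence $\eta(\tau)\to0$ as $\tau\downarrow0$. By symmetry, it suffices to show that $\eta(\tau)=0$ for some $\tau>0$.

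Suppose not. Choose $X_i$ with $t\le T+1/i$ and $d/Q\ge(1-1/i)\,\eta(1/i)$. Rescale about $X_i$ so that $Q(0)=1$. With $\delta_i=d(0)\in(0,1]$, we have
$$d\le(1+o(1))\,\delta_iQ\qquad\text{for }t\le0.$$

First, $\delta_i\to0$. Otherwise $Q(X_i)\to\infty$ along a subsequence, and by Theorem A the rescaled flows converge to models satisfying the hypothesis of Lemma 11. These models agree for $t\le0$ and are regular at the origin. Smooth convergence then gives $\delta_i\to0$ after all.

It follows that both rescaled flows converge smoothly, in a backward neighbourhood of the origin, to the same flow. Write $\mathcal M'$ as the normal graph of $V_i$ over $\mathcal M$. By Schauder estimates, $V_i/\delta_i$ subconverges to a solution of
$$(\nabla_t-\Delta)V=\langle A_{kl},V\rangle A_{kl}.$$
It satisfies $|V|\le Q$ for $t\le0$, with equality at the origin. There, by (4),
$$0\le\Box(|V|-Q)\le|A|^2Q-2|A|^2Q<0.$$
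This contradiction completes the proof of Theorem B. ∎

## 6. Topology

### 6.1 The flow sweeps out a handlebody

Let $\mathcal M$ be the compact singular flow from $F_0$. The map $F$ is locally injective: at regular points because $H\ne0$, and at singular points by Theorem A.

By Lemma 10, regard $\mathcal M$ as a subset of a flat manifold $Y$, with the continuous time function $u$. Choose $t_0>0$ so that $\{u\le4t_0\}$ is a smooth collar of $M$.

**Blow-ups.** Let $u(x_i)\ge t_0$ and $r_i\to0$. We claim that $(\mathcal M-x_i)/r_i$ subconverges to an $(n+1)$-plane $P$, and that suitable positive multiples of $u-u(x_i)$ converge locally uniformly to a function $U$ on $P$. Here $U$ is either nonconstant and linear, or the arrival time of a nonflat model with $|A|^2\le|H|^2/m$.

This is clear if $x_i$ tends to a regular point. Otherwise $\rho_i=\rho(x_i)\to0$. If $|y_i-x_i|=O(r_i)$, then $s_i=u(y_i)-u(x_i)\to0$. Lemma 2, applied at the scale $\max\{|s_i|^{1/2},\rho_i\}$ whenever this is much larger than $r_i$, gives
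$$|s_i|=O(r_i^2+r_i\rho_i).$$
So no parabolically distant part of the flow contributes to the limit. If $\rho_i=O(r_i)$, Theorem A at scale $r_i$ gives the second alternative. If $\rho_i/r_i\to\infty$, smooth convergence at scale $\rho_i$ gives the first.

**Smoothing the set.** We use a construction in the style of Reifenberg and Fefferman–Mitter–Narayanan. For small $r$, take a maximal $r$-separated set $\{x_a\}$ in $\{u\ge t_0\}$. On the $r$-neighbourhood of $\{u\ge t_0\}$, take a partition of unity $\chi_a$ subordinate to the balls $B(x_a,3r)$, with scale-invariant derivative bounds.

Let $D_a$ be half the squared distance to $\mathcal M$ if $u(x_a)\le3t_0$. Otherwise let it be half the squared distance to a plane that best approximates $\mathcal M$ in $B(x_a,10r)$. Put $D=\sum\chi_aD_a$.

In every blow-up at scale $r$, the function $D/r^2$ converges smoothly to $\frac12\operatorname{dist}_P^2$. Let $\Pi$ be the spectral projection of $\nabla^2D$ for the eigenvalues near $1$.

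By the implicit function theorem, the equation $\Pi\nabla D=0$ defines a smooth $(n+1)$-manifold within distance $r/2$ of $\mathcal M$. Its blow-ups converge smoothly to $P$, and it agrees with $\mathcal M$ near $\{u=2t_0\}$. Joining it to the collar gives a compact manifold $W\subset Y$ with $\partial W=M$. The map $\pi|_W$ is an immersion extending $F_0$.

**Smoothing the function.** Transfer $u$ to $W$ by a measurable nearest-point map. Let $\bar u$ be its normalized average over $W$ against $\zeta((x-y)/r)$, where $\zeta$ is a radial mollifier that is positive on the open unit ball. In the collar, $\bar u\to u$ in $C^1$ as $r\to0$. So we can patch $\bar u$ to $u$ there without creating critical points.

In blow-ups, $\bar u$ converges smoothly to $U*\zeta$. If the blow-ups are centred at critical points of $\bar u$, then $\nabla(U*\zeta)(0)=0$. So $U$ is the concave arrival time of a model.

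Let $v$ lie in the kernel of $\nabla^2(U*\zeta)(0)$. The matrix-valued measure $\nabla^2U$ is nonpositive, so $\partial_vU$ is constant on the unit ball. The constant is zero, because $0$ is a critical point.

Hence, at a regular point of the model in that ball, $v$ is tangent to the time slice and lies in the null space of $A$. The inequality $|A|^2\le|H|^2/m$ forces $\operatorname{rank}A\ge m$. So the kernel has dimension at most $n-m$.

For small $r$, the Hessian of $\bar u$ therefore has at least $m+1$ negative eigenvalues at every critical point. A small perturbation of $-\bar u$ is a Morse function that is maximal on $\partial W$ and has all indices at most $n-m$. This gives the handle decomposition.

### 6.2 The converse

We adapt the bending construction of Gromov–Lawson and Lawson–Michelsohn. Let $W$ have handles of index at most $n-m$. Embed it, with an external collar, in a Euclidean space.

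Put $\Gamma(h)=\sqrt{c_0}\operatorname{tr}h-|h|$. A hypersurface of $W$ with second fundamental form $h$ is pinched provided $\Gamma(h)>C_W:=\sup|A_W|$. The function $\Gamma$ is homogeneous, superadditive and Lipschitz. It is at least some $\gamma>0$ on orthogonal projections of rank at least $m$. So small geodesic balls serve as $0$-handles.

Suppose a domain $\Omega$ has $\Gamma\ge\Gamma_0>C_W$ on its boundary. Let $E$ be the core of the next handle, of dimension $p\le n-m$. Arrange that $E$ is a union of normal geodesics near $\partial\Omega$.

Let $s$ be the signed distance to $\partial\Omega$, and let $r$ be the distance to $E$, slightly extended. Then $\nabla^2r=\Pi'/r+O(1)$, where $\Pi'$ is a projection of rank $n-p\ge m$. Moreover, $\langle\nabla r,\nabla s\rangle$ and $\Pi'\nabla s$ are $O(r)$.

Take a curve in the $(r,s)$-plane with outward normal $(\sin\vartheta,\cos\vartheta)$, $0\le\vartheta\le\pi/2$, and curvature $\kappa$. Up to a factor $1+O(r)$, the second fundamental form of its preimage is the restriction of
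$$\sin\vartheta\,\nabla^2r+\cos\vartheta\,\nabla^2s+\kappa\,(\cos\vartheta\,dr-\sin\vartheta\,ds)^2.$$
Therefore
$$(1+O(r))\,\Gamma(h)\ge\Gamma_0+\gamma\frac{\sin\vartheta}r-C\big(|\kappa|+\sin\vartheta+s\big).\tag{7}$$

Fix small $r_0$ and $\eta$. Starting from $s=0$ at $r=r_0$, define the curve on $r_1\le r\le r_0$ by
$$\sin\vartheta=(r_1/r)^\eta\chi(r),$$
where $\chi=1$ on $[0,r_0/2]$ and $\chi=0$ near $r_0$. As $r_1\to0$, its height $\int\tan\vartheta\,dr$ tends to zero, and
$$|\kappa|=\Big|\frac{d\sin\vartheta}{dr}\Big|\le\eta\frac{\sin\vartheta}r+o(1).$$
So (7) gives $\Gamma>C_W$.

At $r=r_1$ the curve is vertical. Join it to the vertical ray, and smooth the junction keeping $|\kappa|\le2\eta/r_1$. Then continue as the tube of radius $r_1$ about $E$, on which $\Gamma\ge\gamma/r_1-C$.

This attaches the handle and preserves $\Gamma>C_W$. By induction, $\partial W$ has a pinched embedding. Theorem C is proved. ∎

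### 6.3 Proof of Corollary D

The manifold $W$ has the homotopy type of a complex of dimension at most $n-m<m$. Dually, it is obtained from $M$ by attaching cells of dimension at least $m+1$. Thus $\pi_i(M)\cong\pi_i(W)$ for $i<m$.

If $M$ is a homotopy sphere, then $W$ is contractible. For $n\ge5$ it is a ball, by the h-cobordism theorem. For $n\le4$ we have $m=n$, so $W$ is already a ball.

For $k=3$, every finitely presented group is the fundamental group of a $2$-handlebody, and hence of its boundary. If $M$ is simply connected, Smale's minimal handle theorem builds $W$ from one $0$-handle and some $2$-handles. The attaching circles are unknotted and unlinked in $S^n$. So $W$ is a ball or a boundary connected sum of disc bundles over $S^2$. Conversely, Theorem C realizes all of these. ∎

## References

- [AB] B. Andrews, C. Baker, Mean curvature flow of pinched submanifolds to spheres, *J. Differential Geom.* 85 (2010).
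- [AS] L. Ambrosio, H. M. Soner, Level set approach to mean curvature flow in arbitrary codimension, *J. Differential Geom.* 43 (1996).
- [Br] S. Brendle, A sharp bound for the inscribed radius under mean curvature flow, *Invent. Math.* 202 (2015).
- [CCMS] O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, Mean curvature flow with generic initial data, *Invent. Math.* 237 (2024).
- [ES] L. C. Evans, J. Spruck, Motion of level sets by mean curvature I, *J. Differential Geom.* 33 (1991).
- [HK1] R. Haslhofer, B. Kleiner, Mean curvature flow of mean convex hypersurfaces, *Comm. Pure Appl. Math.* 70 (2017).
- [HK2] R. Haslhofer, B. Kleiner, On Brendle's estimate for the inscribed radius under mean curvature flow, *IMRN* (2015).
- [Il] T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, *Mem. AMS* 520 (1994).
- [LN] S. Lynch, H. T. Nguyen, High codimension mean curvature flow with surgery (the source paper).
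- [ST] S. Stuvard, Y. Tonegawa, End-time regularity theorem for Brakke flows, *Math. Ann.* (2024).
- [SW] F. Schulze, B. White, A local regularity theorem for mean curvature flow with triple edges, *J. Reine Angew. Math.* 758 (2020).
- [Wa] X.-J. Wang, Convex solutions to the mean curvature flow, *Ann. of Math.* 173 (2011).
- [W1] B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, *J. Reine Angew. Math.* 488 (1997).
- [W2] B. White, The size of the singular set in mean curvature flow of mean-convex sets, *J. AMS* 13 (2000).
- [W3] B. White, A local regularity theorem for mean curvature flow, *Ann. of Math.* 161 (2005).
- [W4] B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, *Duke Math. J.* 148 (2009).
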